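# Probably approximately correct prediction with tree models over any finite alphabet

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree-structured graphical model is often fitted in order to answer queries about a few variables at a time. For $n$ variables, $O(\log n)$ samples contain enough information to do this, but a polynomial-time learner with that sample size was known only for Ising models without external field. We give such a learner for all tree models over any fixed finite alphabet. It outputs a tree model on the observed variables whose $k$-wise marginals are all $\varepsilon$-accurate, using $\mathrm{poly}(k/\varepsilon)\log n$ samples. It makes no assumption on the parameters and tolerates misspecified or corrupted data. Our first result organizes approximate Markov blankets into a hierarchy. The second turns the hierarchy into a tree, and the third fits parameters whose errors do not accumulate along long paths. None of the three recovers the true tree.

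## 1 Introduction

Let $P$ be an unknown distribution of variables $(X_v)_{v\in V}$, where $|V|=n\ge2$ and each variable takes values in an alphabet $\Sigma$ of size $q\ge2$. Suppose $P$ is a *tree model*, meaning that it is Markov with respect to some tree on $V$. We wish to learn a tree model $Q$ that predicts well from partial observations. Following Bresler and Karzand (2020), we measure its error by
$$\mathrm{loc}_k(P,Q)=\max_{|S|\le k}\|P_S-Q_S\|_1 .$$
The average error of any posterior given $k-1$ observed variables is at most $2\,\mathrm{loc}_k(P,Q)$.

**The PAC local tree learning (PAC-LTL) problem.** Given (1) a tolerance $\varepsilon\in(0,1]$, (2) a failure probability $\delta$, (3) an order $k\ge2$, and (4) sample access to a tree model $P$, output a tree model $Q$ on $V$ with $\Pr(\mathrm{loc}_k(P,Q)\le\varepsilon)\ge1-\delta$.

For fixed $q,k,\varepsilon$, all $k$-wise marginals can be estimated from $O(\log n)$ samples, and exhaustive search over trees then finds a model matching them. The difficulty is to do this in polynomial time. Boix-Adserà, Bresler and Koehler (2021) achieved it for Ising models without external field. There, correlations multiply along paths, which makes tree-metric algorithms applicable.

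That leaves open general tree models, including binary ones with an external field. Over larger alphabets the usual substitute for correlation, the determinant of the transition matrix, can vanish even when a bit is transmitted perfectly. To our knowledge, the only efficient guarantees for general tree models come from learning the entire joint distribution, which takes $\widetilde\Theta(n)$ samples (Daskalakis and Pan, 2021; Bhattacharyya et al., 2023).

We close this exponential gap with an idea that Choo, Squires, Bhattacharyya and Sontag (2024) used for covariate adjustment. They run a fixed collection of approximate conditional independence tests on one sample and accept *any* Markov blanket that passes. They then bound the downstream error by the test tolerance. The true structure serves only to show that some candidate passes, so no faithfulness assumption is needed. We need a consistent family of blankets, and their errors must be controlled along paths of unbounded length.

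### 1.1 Our main results

For a law $A$ of $(U,M)$ and a law $B$ of $(M,Z)$ with common $M$-marginal $\mu$, write
$$(A\circ B)(a,c)=\sum_{b:\mu(b)>0}A(a,b)B(b,c)/\mu(b).$$

**Definition 1 (Defect).** The *defect* of a triple under $P$ is $D(u,m,v)=\|P_{uv}-P_{um}\circ P_{mv}\|_1$. A tree on $V$ is *$\theta$-Markov* if $D(u,m,v)\le\theta$ whenever $m$ lies on its path from $u$ to $v$.

**Definition 2 (Blanket hierarchy).** A *$\kappa$-hierarchy* is a rooted tree whose nodes $z$ carry a nonempty *cluster* $R_z\subseteq V$ and a *separator* $s_z\in V$, such that:

1. The root has cluster $V$. The clusters of the children of $z$ are proper subsets of $R_z$ that partition $R_z\setminus\{s_z\}$.
2. $D(x,s_z,o)\le\kappa$ whenever $x$ lies in the cluster of a child of $z$ and $o\in V$ lies outside that cluster.

Thus $s_z$ is an approximate Markov blanket, for pairs, of each child cluster. It need not belong to $R_z$, so one variable may be used many times.

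Throughout, $\widehat P$ is the empirical distribution of a table with $N$ rows. Constants in running times may depend on $q$, and we suppress the bit length of the tolerance parameters.

**Theorem 1 (Hierarchy discovery).** *Let $0<\kappa\le1/(12q)$. Suppose $\mathrm{loc}_2(P,\widehat P)\le\kappa^{42q}$ for some tree model $P$. Then a $\kappa$-hierarchy for $\widehat P$ can be found in time $n^{O(q)}\mathrm{poly}(N)$.*

The second result removes the repeated separators.

**Theorem 2 (From hierarchies to trees).** *Let $0<\theta\le1/(4q)$. Given a $\theta^{60q^2}$-hierarchy for $\widehat P$, a $\theta$-Markov tree for $\widehat P$ can be found in time $\mathrm{poly}(n,N)$.*

Even on such a tree, using the empirical edge marginals can fail, because a small error on each edge builds up along a long path. The third result prevents this.

**Theorem 3 (Parameter fitting).** *Let $0<\xi\le2^{-q-3}$. Given a $\xi^{9^{q^2}}$-Markov tree for $\widehat P$, a model $Q$ on that tree with $\mathrm{loc}_2(\widehat P,Q)\le4\xi$ can be found in time $\mathrm{poly}(n,N)$.*

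No tolerance above depends on $n$. Combining the three results solves PAC-LTL.

**Theorem 4 (PAC local tree learning).** *For every $q$ there is $C_q=2^{O(q^2)}$ such that PAC-LTL can be solved with*
$$N=(2k/\varepsilon)^{C_q}\log(n/\delta)$$
*samples in time $n^{O(q)}\mathrm{poly}(N)$. The algorithm is deterministic given the table. It achieves $\mathrm{loc}_k(P,Q)\le\varepsilon$ on every table with $\mathrm{loc}_2(P,\widehat P)\le(\varepsilon/2k)^{C_q/3}$.*

The last sentence covers misspecification and adversarial corruption of a small constant fraction of the rows.

The dependence on $n$ is optimal. Take independent fair bits, except that one unknown variable copies $X_1$. Any $Q$ with $\mathrm{loc}_2(P,Q)<1/2$ identifies that variable, and each sample carries at most one bit about its identity. Fano's inequality then requires $\Omega(\log n)$ samples.

We do not obtain the optimal dependence on $\varepsilon$. For zero-field Ising models, the $O(\varepsilon^{-2}\log n)$ bound of Boix-Adserà et al. remains better.

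### 1.2 Overview of technical results

The algorithm must avoid losing a little accuracy at each of unboundedly many steps. The resource that prevents this is dimension: the functions of one variable form a space of dimension at most $q$. The following lemma limits the number of consecutive improvements in both Theorem 1 and Theorem 2.

**Lemma 5 (No long chains).** *Let $0<\gamma\le1/8$. Let $H_0,\dots,H_q$ be the spaces of functions of $q+1$ random variables, each taking at most $q$ values. There are no $b_1,\dots,b_q$ in the unit ball of $L^2$ with*
$$\mathrm{dist}(b_i,H_{i-1})\ge\gamma\quad\text{and}\quad \mathrm{dist}(b_i,H_j)\le\gamma^{2q}\qquad\text{for all }1\le i\le j\le q.$$

For Theorem 1, we show that each cluster of some valid hierarchy is specified by $O(q)$ tests, however deep it lies. Dynamic programming can then search all candidates.

For Theorem 3, we look for a coarsening of a variable that is an approximate blanket of an earlier variable. While this coarsening remains predictable, we edit the table so that it is transmitted exactly, and we recurse inside that region.

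Finally, it is enough to control pairs.

**Lemma 6 (Pairs suffice).** *If $P$ and $Q$ are tree models, possibly on different trees, then $\mathrm{loc}_k(P,Q)\le40k^2\sqrt{q\,\mathrm{loc}_2(P,Q)}$.*

### 1.3 Organization of the paper

Section 2 collects notation and basic inequalities. Section 3 proves Theorem 1, and Section 4 proves Theorems 2–4. Section 5 lists open problems. Appendix A discusses related work, and Appendix B proves Lemmas 5–8.

## 2 Preliminaries

**Notation.** For probability laws and probability vectors, $\|\cdot\|$ is the $\ell_1$ norm. For random variables it is the $L^2$ norm, with inner product $\langle\cdot,\cdot\rangle$. Let $H_v$ be the space of functions of $X_v$, let $B_v\subset H_v$ be those bounded by $1$ in absolute value, and let $\Pi_v=\mathbb E[\,\cdot\mid X_v]$. Write $1_{v,\sigma}$ for the indicator of $X_v=\sigma$. The index $\varnothing$ denotes a constant variable. In a rooted tree, "above" and "below" allow equality.

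**A short note on tree models.** Zero probabilities are allowed. We use the global Markov property: the components of the tree minus $m$ are independent given $X_m$. The *median* of three vertices is the vertex lying on all three connecting paths.

### 2.1 Composing pair laws

The operation $\circ$ is associative. Directly from the definitions,
$$\max_{\varphi\in B_u,\psi\in B_v}\langle\varphi,(I-\Pi_m)\psi\rangle\;\le\;D(u,m,v)\;\le\;q\max_{\varphi\in B_u,\psi\in B_v}\langle\varphi,(I-\Pi_m)\psi\rangle.\tag{1}$$

**Lemma 7.** *If $A,B$ have middle marginal $\mu$ and $A',B'$ have middle marginal $\mu'$, then*
$$\|A\circ B-A'\circ B'\|\le\|A-A'\|+\|B-B'\|+\|\mu-\mu'\|.$$
*In particular, changing every pair law by at most $\eta$ changes every defect by at most $4\eta$.*

### 2.2 Testing separators

Choo et al. measure approximate conditional independence by
$$\Delta(u,v\mid a)=\mathbb E\,\|P(X_u\mid X_v,X_a)-P(X_u\mid X_a)\|,$$
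which is at least $D(u,a,v)$. We test it through a statistic that is monotone along the true tree. Define
$$J(u;w)=\sum_\sigma\|\Pi_w1_{u,\sigma}\|^2,\qquad \lambda(u,v\mid a)=\max_{w\in V}\min\{J(u;w)-J(u;a),\;J(v;w)-J(v;a)\}.$$
So $\lambda$ is small when no variable is much more informative than $a$ about both $u$ and $v$. Hats denote values under $\widehat P$.

**Lemma 8.** *The quantity $J(u;w)$ lies in $[0,1]$, depends only on the law of $(X_u,X_w)$, and is $1$-Lipschitz in that law. Passing $X_w$ through a channel cannot increase it. In a tree model:*

*(a) If $m$ lies on the path from $u$ to $w$, then $J(u;m)-J(u;w)=\sum_\sigma\|(\Pi_m-\Pi_w)1_{u,\sigma}\|^2$.*

*(b) If $a$ lies on the path from $u$ to $v$, then $\lambda(u,v\mid a)=0$.*

*(c) For all $u,v,a\in V$, $\Delta(u,v\mid a)\le\sqrt{q\,\lambda(u,v\mid a)}$.*

## 3 Finding a blanket hierarchy

Put $\Gamma=\kappa^3$ and $\eta=\Gamma^{14q}=\kappa^{42q}$. By Lemma 8, $|\widehat\lambda-\lambda|\le2\eta$ for all arguments.

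A *list* $L$ is a set of pairs $(a,t)$ with $a\in V\cup\{\varnothing\}$ and $t\in\mathbb R$. It defines a graph $G_L$ on $V$, in which $uv$ is an edge exactly when $\widehat\lambda(u,v\mid a)>t$ for every $(a,t)\in L$. Call $L$ *short* if $|L|\le2q+1$. Each $a$ has at most $n^2+1$ inequivalent thresholds, so short lists define $n^{O(q)}$ graphs.

> **Algorithm 1: BlanketHierarchy**
>
> 1. Let $\mathcal F$ consist of $V$ and all components of the graphs $G_L$ with $L$ short.
> 2. Go through $C\in\mathcal F$ in order of increasing size. Mark $C$ *solved* if there are $s\in V$ and a short list $L$ such that:
>    - $C\setminus\{s\}$ is a possibly empty union of components $C_i$ of $G_L$, each solved and a proper subset of $C$;
>    - $\widehat\lambda(x,o\mid s)\le\Gamma-2\eta$ for all $i$, all $x\in C_i$ and all $o\notin C_i$.
> 3. Return the hierarchy recorded for $V$.

Root the true tree $T$ anywhere. Suppose we cut along the root path of a vertex $v$, using each vertex of the path as a test. The resulting clusters are nested, but they depend on the entire path. The next lemma chooses the thresholds so that only a few tests matter.

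**Lemma 9 (Short lists).** *There are thresholds $t(a)\in[2\eta,\Gamma-6\eta]$, for $a\in V\cup\{\varnothing\}$, with the following property. Let $F(v)$ list the pairs $(a,t(a))$ for $a=\varnothing$ and for all $a$ above $v$. Then $F(v)$ has a short sublist $L(v)$, containing $(v,t(v))$, such that $G_{L(v)}$ and $G_{F(v)}$ have the same edges among the vertices below $v$.*

**Proof.** Set
$$\zeta=\frac{\Gamma}{5q},\qquad \tau=\Gamma^{12q+1},\qquad M=\lfloor1/\tau\rfloor+1,\qquad g=\zeta+4\eta(M+1).$$
Since $\Gamma\le1/(12q)$, we have $g\le2\zeta$ and $\sqrt{q\tau}\le(\zeta/2q)^{2q}$.

Consider a path descending from the root. Call its vertices *times*, and prepend $\varnothing$ as the first time.

**Windows.** We define nested intervals of times, called windows. The first time of a window is its *head*. The entire sequence is the window of depth $0$.

Given a window of depth $j$ with head $w$, split its remaining times into consecutive *epochs*. An epoch starting at $r$ is *alive* at time $s$ if
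$$J(u;r)-J(u;w)>\zeta\quad\text{for some }u\text{ below }s.$$
The epoch ends with the first time at which it is not alive, or earlier if the window ends. Split each epoch into the maximal intervals on which $\lfloor J(r;s)/\tau\rfloor$ is constant as a function of $s$. These are the windows of depth $j+1$. By Lemma 8(a), an epoch has at most $M$ of them.

Every time is the head of exactly one window. The depth of that window and its position in its epoch depend only on the path up to that time.

**The depth is at most $q$.** Otherwise there are nested windows of depths $0,\dots,q$, each containing at least two times. Let $w_0,\dots,w_q$ be their heads. Fix $j\ge1$, and let $r$ start the epoch containing the window of depth $j$. That epoch is alive at $w_j$. So there are $u$ below $w_j$ and $\sigma\in\Sigma$ such that $f=1_{u,\sigma}$ and $\varphi=\Pi_rf$ satisfy
$$\|\varphi\|^2-\|\Pi_{w_{j-1}}f\|^2>\zeta/q.$$
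Put $b_j=\Pi_{w_j}\varphi$. The Markov property gives $\langle b_j,f\rangle=\langle\varphi,f\rangle=\|\varphi\|^2$. Hence
$$\mathrm{dist}(b_j,H_{w_{j-1}})\ge\langle(I-\Pi_{w_{j-1}})b_j,f\rangle\ge\|\varphi\|^2-\|\varphi\|\,\|\Pi_{w_{j-1}}f\|>\frac{\zeta}{2q}.$$
For $i\ge j$, the time $w_i$ lies in the window headed by $w_j$, so $J(r;w_j)-J(r;w_i)\le\tau$. Since $\varphi\in B_r$, Lemma 8(a) and Cauchy–Schwarz give $\|b_j-\Pi_{w_i}\varphi\|\le\sqrt{q\tau}$. This contradicts Lemma 5 with $\gamma=\zeta/2q$.

**Thresholds.** Let $t(\varnothing)=(q+1)g$. If $a$ heads a window of depth $j\ge1$ that is the $i$th in its epoch, let
$$t(a)=(q+1-j)g+4\eta i.$$
All thresholds lie in $[g,(q+2)g]\subseteq[2\eta,\Gamma-6\eta]$. The threshold of any head of depth $j$ exceeds that of any head of greater depth by at least $\zeta+4\eta$.

**Domination.** Fix $v$. For times $a,a'$ up to $v$, say that $a'$ *dominates* $a$ if, for some $d\ge0$,
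$$t(a')\ge t(a)+4\eta+d\quad\text{and}\quad J(u;a)-J(u;a')\le d\ \text{ for all }u\text{ below }v.$$
For $x,y$ below $v$, this implies $\widehat\lambda(x,y\mid a')\le\widehat\lambda(x,y\mid a)+4\eta+d$. So $a'$ removes every edge below $v$ that $a$ removes. If $a'$ is later than $a$, then $d=0$ is admissible by Lemma 8(a).

Let $W_0\supset\dots\supset W_p$ be the windows containing $v$, where $p\le q$ and $v$ heads $W_p$. Consider a time $a$ up to $v$ that heads none of them. For some $j<p$, it lies in a window $W'$ of depth $j+1$ inside $W_j$ that precedes $W_{j+1}$.

- If $a$ does not head $W'$, then the head of $W_{j+1}$ dominates $a$.
- If $a$ heads $W'$ and $W'$ is not last in its epoch, then the next head of depth $j+1$ in that epoch dominates $a$.
- Suppose a complete epoch of $W_j$, starting at $r$, lies between $W'$ and the epoch of $W_{j+1}$. Let $w$ head $W_j$. That complete epoch has ceased to be alive, so $J(u;a)-J(u;w)\le J(u;r)-J(u;w)\le\zeta$ for all $u$ below $v$. Thus $w$ dominates $a$.

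For each $j$, these cases miss at most one time: the last head of depth $j+1$ in the epoch just before that of $W_{j+1}$. Let $L(v)$ consist of these exceptional times and the heads of $W_0,\dots,W_p$. It has at most $2q+1$ entries. Domination strictly increases the threshold, so every chain of dominations reaches $L(v)$. ∎

**Proof of Theorem 1.**

**Correctness.** Every accepted test has $\lambda(x,o\mid s)\le\Gamma$. By Lemmas 8(c) and 7, the corresponding defect under $\widehat P$ is at most $\sqrt{q\Gamma}+4\eta\le\kappa$. So any output is a $\kappa$-hierarchy.

**Existence of an output.** By Lemma 8(b) and $t(v)\ge2\eta$, neither $G_{L(v)}$ nor $G_{F(v)}$ has an edge that touches $v$ or joins two components of $T-v$. By Lemma 9, the two graphs therefore have the same components strictly below $v$. Call these the *$v$-clusters*.

A $v$-cluster $C'$ passes the test with separator $v$. Indeed, let $x\in C'$ and $o\notin C'$. If $o$ is not below $v$, then $\lambda(x,o\mid v)=0$. Otherwise $\widehat\lambda(x,o\mid a)\le t(a)$ for some entry of $F(v)$, and Lemma 8(a) gives
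$$\widehat\lambda(x,o\mid v)\le t(a)+4\eta\le\Gamma-2\eta.$$

We show, from the leaves upward, that every $v$-cluster $C$ is solved. It lies below a single child $v'$ of $v$. Since $G_{F(v')}\subseteq G_{F(v)}$, the set $C\setminus\{v'\}$ is a union of $v'$-clusters, which are solved by induction. Either $C$ is itself a $v'$-cluster, or it is solved using $v'$ and $L(v')$. In the same way, the root of $T$ solves $V$.

**Running time.** There are $n^{O(q)}$ triples $(C,s,L)$ to examine. ∎

## 4 From hierarchies to tree models

In Sections 4.1 and 4.2, all probabilities refer to the table. Neither section uses the true tree.

### 4.1 Removing repeated separators

Put $\beta=\theta^4$, $\gamma=\beta^{3q}$ and $\kappa=\gamma^{5q}=\theta^{60q^2}$. Then
$$q\sqrt{2\kappa}\le\gamma^{2q},\qquad 3q\gamma\le\beta^{2q}.\tag{2}$$
For a node $z$ of the hierarchy, abbreviate $\Pi_z=\Pi_{s_z}$ and $H_z=H_{s_z}$. By (1),
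$$|\langle\varphi,(I-\Pi_z)\psi\rangle|\le\kappa\qquad(\varphi\in B_x,\ \psi\in B_o)\tag{3}$$
whenever $x$ is in a child cluster of $z$ and $o$ is outside it. This also holds whenever $x\in R_z$ and $o\notin R_z$. The separator of a proper ancestor of $z$ is never in $R_z$.

Call $z$ a *home* if $s_z\in R_z$. Each variable is the separator of exactly one home. Every other node has at least two children, so there are at most $2n$ nodes.

The *views* of $z$ are the functions $\Pi_z\varphi$ with $\varphi\in B_x$ and $x\in R_z$. A variable $m$ *$\alpha$-covers* $z$ if every view of $z$ is within $\alpha$ of $H_m$. By convexity, this can be checked on $\pm1$-valued $\varphi$. Call $z$ *anchored* if some $m\in R_z$ $\gamma$-covers it. Every home is anchored, including the root.

**Lemma 10 (Moving up).** *If $z$ is not anchored and $y$ is its nearest anchored ancestor, then every view of $z$ is within $\beta$ of a view of $y$.*

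**Proof.** For a node $z$ that is not a home, let $z^+$ be its lowest ancestor whose cluster contains $s_z$. Let $y'\ne z$ lie on the path from $z$ to $z^+$, and let $\varphi\in B_x$ with $x\in R_z$. The child cluster of $y'$ containing $x$ excludes $s_z$, and $R_z$ excludes $s_{y'}$. Applying (3) twice gives
$$\|\Pi_z\varphi-\Pi_{y'}\varphi\|^2=\langle\varphi,(I-\Pi_{y'})\Pi_z\varphi\rangle+\langle\varphi,(I-\Pi_z)\Pi_{y'}\varphi\rangle\le2\kappa.\tag{4}$$

Set $z_0=z$ and $z_{i+1}=z_i^+$ for as long as $z_i$ is not anchored. Suppose none of $z_0,\dots,z_q$ is anchored. For $i\ge1$ we have $s_{z_{i-1}}\in R_{z_i}$, so some view $b_i$ of $z_i$ is more than $\gamma$ from $H_{z_{i-1}}$. By (4), it is within $q\sqrt{2\kappa}$ of $H_{z_j}$ for all $j\ge i$. By (2), this contradicts Lemma 5.

So $y$ lies between $z$ and some $z_i$ with $i\le q$. At most $q$ applications of (4) finish the proof. ∎

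**Lemma 11 (Moving down).** *Suppose $m\in R_z$ $\alpha$-covers $z$, where $\alpha\ge\gamma$. If $y$ lies on the path from $z$ to the home of $m$, then every view of $z$ is within $3\alpha$ of a view of $y$.*

**Proof.** Assume $y\ne z$. Let $b$ be a view of $z$ and put $b'=\Pi_mb\in B_m$, so that $\|b-b'\|\le\alpha$. Then $\Pi_yb'$ is a view of $y$. Let $h=(I-\Pi_y)b'$. Since $m\in R_y$ and $s_z\notin R_y$, (3) gives
$$\|h\|^2=\langle h,b\rangle+\langle h,b'-b\rangle\le\kappa+\alpha\|h\|.$$
Hence $\|h\|\le\alpha+\sqrt\kappa\le2\alpha$. ∎

> **Algorithm 2: ContractHierarchy**
>
> 1. Go through the anchored nodes from the top down. When such a node $z_0$ has no *owner*, do the following for $i=0,1,\dots$
>    - If $z_i$ is a home, make $s_{z_i}$ the owner of every node on the path from $z_0$ to $z_i$, and stop.
>    - Otherwise choose $m_i\in R_{z_i}$ that $\gamma$-covers $z_i$, and walk down toward the home of $m_i$. Let $z_{i+1}$ be the first node that is a home, or is anchored and not $\beta$-covered by $m_i$.
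> 2. Give each remaining node the owner of its nearest anchored ancestor.
> 3. Contract the nodes with each owner to one vertex, and return the resulting tree $\widehat T$.

**Proof of Theorem 2.** The paths in Step 1 are disjoint, and each contains exactly one home. The nodes owned by a variable form a connected set containing its home. So $\widehat T$ is a tree on $V$.

**Every node is $5\beta$-covered by its owner.** We first show that Step 1 stops at some $i\le q$. Otherwise, for $1\le i\le q$, some view $b_i$ of $z_i$ is more than $\beta$ from $H_{m_{i-1}}$. By Lemma 11, it is within $3\gamma(j-i)+\gamma\le3q\gamma$ of $H_{m_j}$ for $i\le j\le q$. By (2), this contradicts Lemma 5.

Now take an anchored node on the path, at or below $z_i$ and strictly above $z_{i+1}$. It is $\beta$-covered by $m_i$. Apply Lemma 11 once with $\alpha=\beta$, and then at most $q-1$ times with $\alpha=\gamma$. This puts each of its views within $4\beta$ of a view of the final home, which is a function of the owner. Lemma 10 handles the nodes that are not anchored.

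**The tree is $\theta$-Markov.** Let $m$ be an interior vertex of the $\widehat T$-path from $u$ to $v$. Then some node $z$ owned by $m$ is interior to the hierarchy path between the homes of $u$ and $v$. If $z$ is the home of $m$, then $D(u,m,v)\le\kappa$.

Otherwise the child clusters of $z$, together with $V\setminus R_z$, partition $V$, and $u,v$ lie in different parts. Fix $\varphi\in B_u$ and $\psi\in B_v$. Up to exchanging $u$ and $v$, there are two cases.

*Case 1: $u$ is in a child cluster that does not contain $m$.* Apply (3) with $\psi$ and with $\Pi_m\psi$:
$$|\langle\varphi,(I-\Pi_m)\psi\rangle|\le2\kappa+\|(I-\Pi_m)\Pi_z\varphi\|\le2\kappa+5\beta.$$

*Case 2: $u$ and $m$ are in the same child cluster, and $v\notin R_z$.* Let $h=\varphi-\Pi_m\varphi$. By (3), $|\langle h,\psi\rangle|\le2\kappa+\|\Pi_zh\|$. The function $\Pi_zh$ is a difference of two views, so it is within $10\beta$ of $H_m$. Since $h\perp H_m$ and $\|h\|\le1$, we get $\|\Pi_zh\|^2=\langle h,\Pi_zh\rangle\le10\beta$.

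In both cases, (1) gives $D(u,m,v)\le q(2\kappa+\sqrt{10\beta})\le4q\theta^2\le\theta$. ∎

### 4.2 Fitting the parameters

Let $(Y_v)$ be $\Sigma$-valued columns of a table, indexed by a rooted tree. In this subsection $P$, $D$ and $J$ refer to their empirical law.

A *label* is a random variable $W$ that is a function of $Y_v$ for every non-leaf $v$. We count only values of positive probability. A *repair* is a new set of columns $(Y'_v)$ in which the root and leaves are unchanged and $W$ is still a label. Given a repair, let $Q$ be the tree model with the edge marginals of $Y'$, and put
$$\mathrm{err}(u,v)=\|Q_{uv}-P_{uv}\|.$$

**Lemma 12 (Repair).** *Let $0<\xi\le2^{-q-3}$, $1\le c\le q$ and $\theta=\xi^{9^{q(q-c)}}$. Suppose there is a label $W$ with $c$ values, and $D(u,m,v)\le\theta$ whenever $u$ is above $m$ and $m$ is above $v$. Then one can compute a repair with $\Pr(Y'_v\ne Y_v)\le\xi$ for all $v$, and with $\mathrm{err}(u,v)\le\xi$ whenever $u$ is above $v$.*

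**Proof.** We begin with two inequalities that hold for any repair. If $m$ is unchanged and lies on the downward path from $u$ to $v$, then Lemma 7 gives
$$\mathrm{err}(u,v)\le\mathrm{err}(u,m)+\mathrm{err}(m,v)+\theta.\tag{5}$$

Next, let $a$ be above $b$ and $b$ strictly above $v$, with $a,b$ unchanged. Suppose $U$ is a function of $Y'_w$ for every $w$ from $b$ to the parent of $v$. Then
$$\mathrm{err}(a,v)\le\mathrm{err}(a,b)+2D(a,U,b)+\theta+2\Pr(Y'_v\ne Y_v).\tag{6}$$
To see this, note that every edge of $Q$ from $b$ to the parent of $v$ preserves the value of $U$. So $P_{Ub}\circ Q_{bv}$ is exactly the law of $(U,Y'_v)$. By Lemma 7, $Q_{av}=Q_{ab}\circ Q_{bv}$ is therefore within
$$\mathrm{err}(a,b)+D(a,U,b)+2\Pr(Y'_v\ne Y_v)$$
of $P_{aU}\circ P_{Uv}$. The latter equals $P_{aU}\circ P_{Ub}\circ P_{bv}$, which is within $D(a,U,b)+\theta$ of $P_{av}$. This proves (6).

We now use downward induction on $c$. If $c=q$, every non-leaf column is a relabeling of $W$. Changing nothing then gives zero error for every ancestor–descendant pair.

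For $c<q$, set
$$\xi'=\xi^2,\qquad t=(\xi')^{9^{q(q-c-1)}},\qquad \ell_c=t^2,\qquad \ell_j=\ell_{j-1}^9,\quad \tau_j=\ell_{j-1}^7\quad(c<j\le q).$$
Then $\theta\le\ell_q$. The induction hypothesis gives accuracy $\xi'$ on any instance with defects at most $t$ and a label with more than $c$ values.

For $c\le j\le q$ we define a subtree called a *$j$-segment*, starting at any non-leaf $a$. Each branch of it stops either at a leaf of the tree or at a non-leaf $b$, called an *end*. Each end comes with a *blanket*: a function $U$ of $Y_b$ that determines $W$, has at most $j$ values, and satisfies $D(a,U,b)\le\ell_j$.

> **Algorithm 3: Segment$(j,r)$**
>
> If $j=q$, the segment consists of $r$ and its children. Each non-leaf child $b$ is an end, with blanket $Y_b$.
>
> If $j<q$, start a *round* at $r$. A round starting at $a$ proceeds as follows.
>
> 1. Grow a $(j+1)$-segment from $a$. Perform Steps 2–4 at each of its ends $b$, with blanket $U$.
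> 2. If some function $U'$ of $Y_b$ determines $W$, has at most $j$ values, and satisfies $D(r,U',b)\le\ell_j$, declare $b$ an end of the $j$-segment with blanket $U'$. Stop on this branch.
> 3. Otherwise, the *run* of $b$ is the maximal subtree rooted at $b$ consisting of non-leaves $v$ with $J(r;v)\ge J(r;b)-\tau_{j+1}$. Its *exits* are the children of run vertices that are outside the run. Edit the run so that $U$ is a label on it, as described below. Repair it recursively to accuracy $\xi'$, with the exits as leaves.
> 4. Start a new round at each non-leaf exit.

Cover the entire tree by starting a $c$-segment at the root, and another at every end of a $c$-segment. Only run vertices other than run roots are ever changed.

**Editing a run.** Consider Step 3, and write $\ell=\ell_j$. The law $P_{rb}$ is within $\theta$ of $P_{ra}\circ P_{ab}$, and likewise with $U$ in place of $b$. Hence
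$$D(r,U,b)\le\ell_{j+1}+2\theta\le3\ell^9.$$
Since Step 2 failed, $U$ has exactly $j+1$ values.

For a random variable $Z$, let $p_Z$ be the conditional law of $Y_r$ given $Z$. Then $D(r,U,b)=\mathbb E\|p_{Y_b}-p_U\|$. Take two values $i,i'$ of $U$ that give the same value of $W$. Let $\mu_i,\mu_{i'}$ be their probabilities and $p_i,p_{i'}$ the corresponding conditional laws. Merging them raises $D(r,U,b)$ by at most
$$\frac{2\mu_i\mu_{i'}}{\mu_i+\mu_{i'}}\,\|p_i-p_{i'}\|.$$
The merged variable fails Step 2, so this quantity exceeds $\ell/2$. Therefore
$$\|p_i-p_{i'}\|\ge\ell/4\qquad\text{and}\qquad\mu_i,\mu_{i'}\ge\ell/8.\tag{7}$$

For $v\ne b$ in the run, write $f_\sigma$ for the indicator of $Y_r=\sigma$. Expanding the squares gives
$$\sum_\sigma\|(\Pi_b-\Pi_v)f_\sigma\|^2=J(r;b)-J(r;v)+2\sum_\sigma\langle(I-\Pi_b)f_\sigma,\Pi_vf_\sigma\rangle\le\tau_{j+1}+2\theta.$$
So $\mathbb E\|p_U-p_{Y_v}\|\le3\ell^9+\sqrt{3q\ell^7}\le\ell^3$.

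Decode $U$ from $Y_v$ by choosing the nearest $p_i$ among the values $i$ consistent with $W$. By (7) and Markov's inequality, the decoder errs with probability at most $8\ell^2<\ell/8$. Every value of $U$ is therefore decoded from some symbol. This follows from (7) if the value shares its $W$-class with another, and is immediate otherwise.

On each row where the decoder errs, replace $Y_v$ by a symbol that decodes to the value of $U$ on that row. Now $U$ is a label on the run. Pair laws have moved by at most $32\ell^2$, so defects are at most $\theta+128\ell^2\le t$, and the recursive call is valid.

After that call, each column of the run has changed with probability at most $2\xi'$. Every ancestor–descendant pair among the run and its exits has error at most $2\xi'$. The variable $U$, and hence $W$, is a function of every column of the run.

**Error from the start of a segment to an end.** We claim that this error is at most $\ell_j$ for a $j$-segment. It is zero for $j=q$. Let $j<q$, and assume the claim for $j+1$.

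Call a round *full* on a given path if the path leaves it through a non-leaf exit $s$. By (6), such a round has $\mathrm{err}(a,s)\le3\ell_{j+1}+\theta$. Lemma 8 gives $J(r;b)\le J(r;a)+\theta$. So a full round lowers $J(r;\cdot)$ by at least $\tau_{j+1}-\theta\ge\tau_{j+1}/2$, and a path has at most $2/\tau_{j+1}$ full rounds.

By (5), any consecutive full rounds, optionally followed by one complete $(j+1)$-segment, have error at most
$$(2/\tau_{j+1}+1)\cdot5\ell_{j+1}\le15\ell_j^2\le\ell_j.$$
This proves the claim.

**Error inside a segment.** Let $E_j$ be the largest error of an ancestor–descendant pair in a $j$-segment, so that $E_q=0$. A downward path in a $j$-segment splits at unchanged vertices into at most five pieces:

1. part of a $(j+1)$-segment;
2. part of a run, up to an exit;
3. a block of full rounds;
4. part of a $(j+1)$-segment;
5. part of a run, possibly with an exit.

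By (5), $E_j\le2E_{j+1}+4\xi'+\ell_j+4\theta\le2E_{j+1}+5\xi'$. Hence $E_c\le5\cdot2^{q-1}\xi'$.

**Error across segments.** Let $u$ be above $v$. If their path splits into at most two pieces, each within a $c$-segment, then $\mathrm{err}(u,v)\le2E_c+\theta$.

Otherwise, let the first $c$-segment that the path traverses completely run from $a$ to $b$. Then $b$ is strictly above $v$. The blanket at $b$ determines $W$ and has at most $c$ values, so it is $W$ up to relabeling. Applying (6) with $U=W$ gives
$$\mathrm{err}(a,v)\le3\ell_c+\theta+4\xi'\le5\xi'.$$
By (5), $\mathrm{err}(u,v)\le E_c+6\xi'$.

In both cases the error is at most $(5\cdot2^q+6)\xi^2\le\xi$. ∎

**Proof of Theorem 3.** Root the tree and apply Lemma 12 with a constant label. This handles ancestor–descendant pairs. For any other pair $u,v$, let $m$ be their lowest common ancestor. Then $Q_{uv}=Q_{um}\circ Q_{mv}$, and Lemma 7 gives
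$$\mathrm{err}(u,v)\le3\xi+D(u,m,v)\le4\xi.$$

The recursion on labels has depth at most $q$, and calls at the same depth use disjoint sets of edges. Each execution of Step 2 examines at most $q^q$ functions. So the running time is polynomial. ∎

### 4.3 A combination algorithm

**Proof of Theorem 4.** Set
$$\xi=(\varepsilon/2k)^{q+13},\qquad\theta=\xi^{9^{q^2}},\qquad\kappa=\theta^{60q^2},\qquad\eta=\kappa^{42q}.$$
Define $C_q$ by $\eta=(\varepsilon/2k)^{C_q/3}$, so that $C_q=2^{O(q^2)}$. Run Algorithms 1 and 2, and fit the parameters by Theorem 3.

**Correctness.** If $\mathrm{loc}_2(P,\widehat P)\le\eta$, then Theorems 1–3 give $\mathrm{loc}_2(P,Q)\le4\xi+\eta\le5\xi$. By Lemma 6, $\mathrm{loc}_k(P,Q)\le40k^2\sqrt{5q\xi}\le\varepsilon$.

**Failure rate and sample complexity.** Apply Hoeffding's inequality to each of the $2^{q^2}$ events concerning each pair of variables. This gives
$$\Pr\big(\mathrm{loc}_2(P,\widehat P)>\eta\big)\le n^22^{q^2}e^{-N\eta^2/2}.$$
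For $N=\eta^{-3}\log(n/\delta)$, the right side is at most $\delta$. ∎

## 5 Conclusion

We have shown that tree models over any fixed alphabet can be learned for prediction in polynomial time from $O(\log n)$ samples.

1. Section 3 found nested approximate blankets by searching over short lists of tests.
2. Section 4.1 contracted them to a tree on the observed variables.
3. Section 4.2 fitted parameters with an error independent of path length.

Two questions remain.

1. Can the sample size be reduced to $O_{q,k}(\varepsilon^{-2}\log n)$? Our exponent $C_q$ is far too large for practical use.
2. Can the sample size and running time be made polynomial in $q$?

## References

- S. Arnborg, D. Corneil, A. Proskurowski. Complexity of finding embeddings in a $k$-tree. *SIAM J. Algebraic Discrete Methods*, 1987.
- A. Bhattacharyya, S. Gayen, P. G. John, S. Sen, N. V. Vinodchandran. Distribution learning meets graph structure sampling. arXiv:2405.07914, 2024.
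- A. Bhattacharyya, S. Gayen, E. Price, V. Y. F. Tan, N. V. Vinodchandran. Near-optimal learning of tree-structured distributions by Chow and Liu. *SIAM J. Comput.*, 2023.
- E. Boix-Adserà, G. Bresler, F. Koehler. Chow-Liu++: Optimal prediction-centric learning of tree Ising models. *FOCS*, 2021.
- G. Bresler, M. Karzand. Learning a tree-structured Ising model in order to make predictions. *Ann. Statist.*, 2020.
- A. Chechetka, C. Guestrin. Efficient principled learning of thin junction trees. *NeurIPS*, 2007.
- D. Choo, C. Squires, A. Bhattacharyya, D. Sontag. Probably approximately correct high-dimensional causal effect estimation given a valid adjustment set. arXiv, 2024.
- C. K. Chow, C. N. Liu. Approximating discrete probability distributions with dependence trees. *IEEE Trans. Inf. Theory*, 1968.
- T. Colcombet. A combinatorial theorem for trees. *ICALP*, 2007.
- C. Daskalakis, Q. Pan. Sample-optimal and efficient learning of tree Ising models. *STOC*, 2021.
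- A. Gupta. Steiner points in tree metrics don't (really) help. *SODA*, 2001.
- M. Narasimhan, J. Bilmes. PAC-learning bounded tree-width graphical models. *UAI*, 2004.
- K. Nikolakakis, D. Kalogerias, A. Sarwate. Predictive learning on hidden tree-structured Ising models. arXiv:1812.04700, 2018.
- I. Simon. Factorization forests of finite height. *Theoret. Comput. Sci.*, 1990.

## Appendix A. Related work

### A.1 Learning trees for prediction

Bresler and Karzand (2020) analyzed the algorithm of Chow and Liu (1968) under local loss for zero-field Ising models. Their bound grows with the largest edge strength. Nikolakakis et al. (2018) treated noisy observations of such models.

The closest work is Boix-Adserà et al. (2021). They removed the dependence on edge strength, allowed misspecification, and showed that Chow–Liu can be arbitrarily suboptimal for local loss. They also reduce $k$-wise error to pairwise error in their setting. Lemma 6 is an analogue for general alphabets.

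### A.2 Learning the joint distribution

Daskalakis and Pan (2021) and Bhattacharyya et al. (2023) proved global guarantees for Chow–Liu with nearly linear sample size. Bhattacharyya et al. (2024) improved the dependence on the alphabet. A linear dependence on $n$ is necessary for those guarantees.

### A.3 Origins of the techniques

Our use of approximate blankets without structure recovery follows Choo et al. (2024). Dynamic programming over separators and components goes back to Arnborg et al. (1987). Narasimhan and Bilmes (2004) and Chechetka and Guestrin (2007) combined it with independence tests, with errors that grow polynomially in $n$.

Section 4.1 plays the role that Steiner point removal (Gupta, 2001) plays for tree metrics. The nested windows and segments are modeled on factorization forests (Simon, 1990) and their deterministic version for trees (Colcombet, 2007). Our proofs do not invoke these results.

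## Appendix B. Deferred proof details

### B.1 Proof of Lemma 5

Let $\Pi$ be the projection onto $H_q$. That space has dimension at most $q-1$ modulo constants, so $\sum_ic_i\Pi b_i$ is constant for some nonzero vector $c$.

Put $K=4/\gamma$, choose $j$ maximizing $|c_j|K^j$, and rescale so that $c_j=1$. Then $|c_i|\le K^{j-i}$ for all $i$. Write
$$b_j=\sum_ic_ib_i-\sum_{i<j}c_ib_i-\sum_{i>j}c_ib_i.$$
Each of the first two sums is within $qK^{q-1}\gamma^{2q}$ of $H_{j-1}$. The third has norm at most $1/(K-1)\le\gamma/3$. Thus
$$\mathrm{dist}(b_j,H_{j-1})\le\tfrac q2(4\gamma)^q\gamma+\gamma/3<\gamma,$$
a contradiction. ∎

### B.2 Proof of Lemma 7

Let $K_b$ and $K'_b$ be the conditional laws given $M=b$ under $B$ and $B'$, chosen arbitrarily on null values. Applying a channel contracts the $\ell_1$ norm, so
$$\|A\circ B-A'\circ B'\|\le\|A-A'\|+\sum_b\mu'(b)\|K_b-K'_b\|.$$
By the triangle inequality, the sum is at most $\|B-B'\|+\|\mu-\mu'\|$. ∎

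### B.3 Proof of Lemma 8

The quantity $1-J(u;w)$ is the least expected squared error in predicting the indicator vector of $X_u$ by a probability vector depending on $X_w$. This loss takes values in $[0,2]$, which gives the Lipschitz bound. Monotonicity under channels is Jensen's inequality.

(a) The Markov property gives $\Pi_w1_{u,\sigma}=\Pi_w\Pi_m1_{u,\sigma}$. Apply Pythagoras' theorem.

(b) For every $w$, the vertex $a$ lies on the path from $w$ to $u$ or on the path from $w$ to $v$. So $\lambda\le0$ by (a), and $w=a$ gives equality.

(c) Let $m$ be the median of $u,v,a$. Taking $w=m$ in the definition of $\lambda$, and using the symmetry of $\Delta$, we may assume that $J(u;m)-J(u;a)\le\lambda(u,v\mid a)$. Since $X_u$ is independent of $(X_v,X_a)$ given $X_m$, Jensen's inequality, Cauchy–Schwarz and (a) give
$$\Delta(u,v\mid a)\le\mathbb E\|P(X_u\mid X_m)-P(X_u\mid X_a)\|\le\sqrt{q\,\lambda(u,v\mid a)}.\qquad∎$$

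### B.4 Proof of Lemma 6

Let $T$ and $T'$ be the trees of $P$ and $Q$. Put $\alpha=\mathrm{loc}_2(P,Q)$ and $\beta=\sqrt{2q\alpha}\ge\alpha$. If $m$ separates $u$ from $v$ in $T'$, then $\lambda(u,v\mid m)$ is zero under $Q$ and hence at most $2\alpha$ under $P$. By Lemma 8(c), $\Delta(u,v\mid m)\le\beta$ under $P$.

We use two standard facts. First, adding all medians to $s\ge2$ vertices of a tree gives at most $2s-2$ vertices, and the marginal on them is a model on the induced contracted tree. Second, any two laws on ordered coordinates satisfy
$$\|P-R\|\le\sum_i\mathbb E_P\|P(\cdot\mid x_{<i})-R(\cdot\mid x_{<i})\|.\tag{8}$$

**From pairs to sets.** Let $A$ be a component of $T'-m$, let $B=V\setminus(A\cup\{m\})$, and let $S\subseteq A\cup B$. Close $S\cup\{m\}$ under medians in $T$, obtaining at most $2|S|$ vertices. Factor their law under $P$ along the contracted tree, rooted at $m$.

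Whenever a vertex $v$ and its parent $p$ lie on opposite sides of $(A,B)$, replace $P(x_v\mid x_p)=P(x_v\mid x_p,x_m)$ by $P(x_v\mid x_m)$. By (8), this changes the law by at most $2|S|\beta$. In the new law the two sides are independent given $X_m$, and the law of $X_m$ is unchanged. Comparing the joint law and each of its two conditional marginals gives
$$\Delta(S\cap A,\,S\cap B\mid m)\le6|S|\beta\quad\text{under }P.$$

**Comparing the models.** Given a set of at most $k$ vertices, close it under medians in $T'$, obtaining at most $2k$ vertices. Root the contracted tree, order parents before children, and apply (8) with $R=Q$.

Consider a vertex $v$ with parent $p$. In $T'$, the vertex $p$ separates $v$ from all other earlier vertices. So replacing the conditional law of $X_v$ given all earlier variables by $P(\cdot\mid x_p)$ costs at most $12k\beta$. Replacing that by $Q(\cdot\mid x_p)$ costs at most $2\alpha$, as in the proof of Lemma 7. The root costs at most $\alpha$. The total is at most
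$$2k(12k\beta+2\alpha)\le28k^2\beta\le40k^2\sqrt{q\alpha}.\qquad∎$$
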